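\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Lef}{\mathbb{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dch}{\mathrm{dch}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\GL}{\mathrm{GL}}

\title{Galois invariance of hypergeometric identities}
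\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every algebraic identity among generalized hypergeometric
functions with variable non-resonant parameters is also satisfied by their
$\ell$-adic Galois conjugates. If its coefficients are algebraic, it holds for
motivic periods, and at $z=1$ for all associators. For resonant parameters, and
for a class of generating series containing all multiple zeta values, every
identity is motivic modulo finitely many numerical period relations. Both results
come from a theorem on arbitrary Euler integrals: their algebraic relations, as
functions of the exponents, are preserved by the kernel of one
finite-dimensional Galois representation.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

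Two centuries of work since Gauss have left a large stock of summation and
transformation formulas for hypergeometric series. When such a formula is
expanded in its parameters, it becomes an infinite family of relations among
multiple zeta values or multiple polylogarithms. Grothendieck's period conjecture
predicts that these relations are motivic, and hence that each formula has an
$\ell$-adic Galois counterpart. We prove this prediction for all formulas with
non-resonant parameters at once, whatever their analytic proofs may be. We also
reduce the resonant case to finitely many questions about numbers.

The closest earlier results are of two kinds.
\begin{itemize}
\item Individual formulas have been transferred, each by its own argument.
Furusho \cite{F} defined an $\ell$-adic ${}_2F_1$ and proved analogues of Gauss's
and Euler's formulas. Asakura and Otsubo \cite{AO} proved several formulas for an
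adelic ${}_2F_1$. Brown \cite{Br} lifted Zagier's evaluation \cite{Z} of
$\zeta(2,\dots,2,3,2,\dots,2)$ to motivic multiple zeta values, and Terasoma
\cite{T} proved it for all associators by carrying a hypergeometric proof over to
that setting.
\item For periods viewed as functions on the base of a family of varieties, the
period conjecture relative to the constants is a theorem of Ayoub \cite{Ay} and
Nori; see also \cite{BT}. In our situation the variety is fixed and the exponents
vary. Brown and Dupont \cite{BD} proposed that there should be a motivic theory
for this situation, and computed the coaction on Lauricella functions.
\end{itemize}

We describe the three versions of the hypergeometric function to be compared.
Fix a number field $k\subset\C$, an odd prime $\ell$, and an isomorphism
$\bar\Q_\ell\simeq\C$. Put $k_\infty=k(\mu_{\ell^\infty})$ and
$G_\infty=\mathrm{Gal}(\bar k/k_\infty)$. Let $s=(s_1,\dots,s_r)$ be variables. A
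{\it linear form} always means an element of $\Z s_1+\dots+\Z s_r$. We use the
rings
$$
\Lambda=\C[e^{\pm2\pi i s_1},\dots,e^{\pm 2\pi i s_r}]\ \subset\
\A=\Lambda[s]\ \subset\ R=\C[[s]]\ \subset\ K=\mathrm{Frac}\,R .
$$

(i). Let $\X=\mathbb P^1\setminus\{0,1,\infty\}$. Let $p$ be a topological path
from $\vec{01}$ to $z$, where $z\in\X(k)$ or $z=\vec{10}$. We write
$G(p)\in\C\langle\langle e_0,e_1\rangle\rangle$ for the regularized transport
along $p$ of the KZ equation $G'=(\frac{e_0}{z}+\frac{e_1}{z-1})G$. For the
straight path, $G(\dch)=\Phi_\KZ$.

Let $a_1,\dots,a_n,b_1,\dots,b_{n-1}$ be linear forms, and put $b_n=0$ and
$q=\sum_\nu(a_\nu-b_\nu)$. Let $E_0$ and $E_0+E_1$ be the companion matrices of
$\prod_\nu(\theta+b_\nu)$ and $\prod_\nu(\theta+a_\nu)$. Here the companion matrix
of $\theta^n+\sum c_j\theta^j$ has ones just above the diagonal and last row
$(-c_0,\dots,-c_{n-1})$. Numbering rows and columns from $0$, we put
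$$
F_j=[G(p)(E_0,E_1)]_{j0}\in R .
$$
This is the expansion at $s=0$ of
$$
\theta^j\,{}_nF_{n-1}(a_1,\dots,a_n;\,1+b_1,\dots,1+b_{n-1};\,z),
\qquad\theta=z\tfrac{d}{dz},
$$
continued along $p$, provided that $j\leqslant n-2$ when $z=\vec{10}$
(cf. \cite{PS}). We call $F_j$ {\it non-resonant} if
\begin{equation}\label{eq:nonres}
a_\nu\neq b_{\nu'}\qquad(1\leqslant\nu,\nu'\leqslant n)
\end{equation}
and if, in the case $z=\vec{10}$, also $q\ne0$ and $j\leqslant n-2$. The parameters
may satisfy any other linear relations. For instance, well-poised series are
allowed.

(ii). For $\sigma\in G_k$ let $f_\sigma^z=p^{-1}\sigma(p)$, an element of the
pro-$\ell$ fundamental group. Let $\iota$ be the comparison map given by
$x_0\mapsto e^{2\pi i e_0}$, $x_1\mapsto\Phi_\KZ^{-1}e^{2\pi i e_1}\Phi_\KZ$ and the
inclusion $\Q_\ell\subset\C$. We put
$$
G(\sigma p)=G(p)\,\iota(f^z_\sigma),\qquad
F_j^\sigma=[G(\sigma p)(E_0,E_1)]_{j0}\in R .
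$$
For $n=2$, the matrix $\iota(f^z_\sigma)(E_0,E_1)$ is, up to a diagonal
conjugation, the one from which the $\ell$-adic hypergeometric function is
extracted in \cite{F}, with $\Phi_\KZ$ in place of an even associator.

(iii). Let $\mathcal O\subset k$ be a ring of $S$-integers, with $S$ finite, over
which all the end points under consideration are integral points of $\X$. Let
$\PP$ be the $\Q$-algebra of motivic periods of mixed Tate motives over
$\mathcal O$, formed with the canonical and Betti fibre functors \cite{DG}. It
has a period map $\per:\PP\to\C$ and a Lefschetz period $\Lef$ with
$\per(\Lef)=2\pi i$. The series $G(p)$ has a canonical lift $G^\mm(p)$, which
gives $F_j^\mm\in\PP[[s]]$. We write $\Phi^\mm=G^\mm(\dch)$.

In our first theorem the series may have different orders, parameters and paths.

\begin{thm}[Galois invariance]\label{thm:Galois}
Let $F^{(1)},\dots,F^{(N)}$ be non-resonant series and let
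$P\in\A[y_1,\dots,y_N]$. If $P(F^{(1)},\dots,F^{(N)})=0$, then
$$
P(F^{(1)\sigma},\dots,F^{(N)\sigma})=0\qquad\text{for all }\sigma\in G_\infty .
$$
\end{thm}

Our second theorem is the period conjecture for these generating series.

\begin{thm}[Hypergeometric identities are motivic]\label{thm:motivic}
The period map is injective on the $\bar\Q$-subalgebra of
$(\PP\otimes\bar\Q)[[s]]$ generated by $\Lef$, the $s_\nu$, the
$e^{\pm\Lef s_\nu}$ and all the non-resonant series $F^\mm_j$.

In particular, a polynomial identity over $\Q[s]$ among non-resonant series with
$p=\dch$ remains true when $\Phi_\KZ$ is replaced by any associator.
\end{thm}

The statements on arbitrary associators, here and below, use the
Deligne--Drinfeld conjecture, which was recently proved (\cite{OAI,W}). Nothing
else depends on it.

To treat resonant parameters we enlarge the class. A pair $(E_0,E_1)$ of square
matrices over $\Q[s]$ is {\it of hypergeometric type} if it is block triangular
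and each diagonal block is either a pair as in (i), with arbitrary linear forms
$a_\nu,b_\nu$, or a pair of linear forms. There is no condition on the other
blocks. The entries of $\Phi_\KZ(E_0,E_1)$ then include every multiple zeta value,
the generating series of Ohno sums, and generating series over the lengths of
strings of $2$'s, such as Zagier's. Let $\PP_w\subset\PP$ be the subalgebra
generated by $\Lef^{\pm1}$ and the periods of weight at most $w$, where
$\zeta^\mm(n)$ has weight $n$. It is finitely generated.

\begin{thm}[Finite determinacy]\label{thm:finite}
Let $(E_0,E_1)$ be of hypergeometric type and let $p_1,\dots,p_N$ be paths as in
{\rm(i)}. There is an integer $w$ such that every polynomial relation over $\A$
among the entries of the matrices $G(p_\nu)(E_0,E_1)$ has the following
properties.

{\rm(1).} It is satisfied by the entries of the $\xi(G^\mm(p_\nu))(E_0,E_1)$, for
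every homomorphism $\xi:\PP\to\C$ which agrees with $\per$ on $\PP_w$.

{\rm(2).} If its coefficients lie in $\Q[s]$, all Taylor coefficients of its
motivic lift lie in the ideal of $\PP$ generated by $\ker(\per|_{\PP_w})$.

{\rm(3).} If the only path is $\dch$, it holds for every complex associator
$(2\pi i,\varphi)$ which agrees with $\Phi_\KZ$ in degrees at most $w$.
\end{thm}

Removing the ideal from (2) would prove the period conjecture for multiple zeta
values, since these occur as constant entries. We prove no new transcendence
statement about numbers.

All three theorems come from the following result. An {\it Euler integral} is an
integral $\int_\gamma f_1^{s_1}\cdots f_r^{s_r}\omega$ on an arbitrary smooth
affine variety over $k$, where the integrand may also contain logarithms
(Definition \ref{def:Euler}). Each one has conjugates $I^\sigma\in R$ for
$\sigma\in G_\infty$ (Definition \ref{def:conjugate}).

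\begin{thm}\label{thm:Euler}
Let $I_1,\dots,I_N$ be Euler integrals. There is a finite-dimensional $\ell$-adic
representation $\rho$ of an open subgroup of $G_k$ containing $G_\infty$ such
that, for every $\sigma\in G_\infty\cap\ker\rho$, the series
$I_1^\sigma,\dots,I_N^\sigma$ satisfy all the polynomial relations over $\A$
satisfied by $I_1,\dots,I_N$.
\end{thm}

The representation $\rho$ is the twisted cohomology of products of the underlying
varieties at one sufficiently general rational value of $s$. In the
hypergeometric case its Frobenius traces are built from hypergeometric sums over
finite fields. So the finite field functions control the $\ell$-adic ones, which
is a link of the kind asked for at the end of \cite{F}. Our tools are the Mellin
transforms of Loeser--Sabbah \cite{LS} and Gabber--Loeser \cite{GL}. The use of
cohomology at one general character as a fibre functor also appears in
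\cite{K2}.

The paper is organized as follows. In \S\ref{sec:complex} we attach a perverse
sheaf to each relation among complex Euler integrals. In \S\ref{sec:l-adic} we
define the conjugates and prove Theorem \ref{thm:Euler}. Theorems
\ref{thm:Galois} and \ref{thm:motivic} are proved in \S\ref{sec:transfer}, and
Theorem \ref{thm:finite} in \S\ref{sec:resonant}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Euler integrals and perverse sheaves}\label{sec:complex}

This section concerns the complex case. Let $T=\mathbb G_m^r$, and let $\LL$ be the
rank one local system of $\Lambda$-modules on $T(\C)$ spanned by the branches of
$t^s=t_1^{s_1}\cdots t_r^{s_r}$. For a closed point $\chi$ of
$\mathrm{Spec}\,\Lambda$, that is, a character of $\pi_1(T(\C))$, we write
$\LL_\chi$ for its specialization. Pullbacks are denoted by the same letters.

\begin{defn}\label{def:Euler}
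An {\it Euler datum} $\mathbf X$ consists of a smooth affine $k$-variety $X$ of pure
dimension $d$, a $k$-morphism $f:X\to T$, units $g_1,\dots,g_e$ on $X$ and
positive integers $m_1,\dots,m_e$, where $e\geqslant0$. Put
$A=\C[u_1,\dots,u_e]/(u_1^{m_1},\dots,u_e^{m_e})$, and let $\E$ be the rank one
local system of $A$-modules spanned by the branches of $g^u$. We put
$$
H(\mathbf X)=H_d(X(\C),\E\otimes_\C\LL)=H^d_c(X(\C),\E\otimes_\C\LL).
$$
For $\gamma\in H(\mathbf X)$ and $\eta\in\Omega^d(X_\C)\otimes_\C A^\vee[s]$, the
{\it Euler integral} is
$$
I(\gamma,\eta)=\int_\gamma f^s\,\langle\eta,g^u\rangle .
$$
It is an entire function of $s$, which we also regard as an element of $R$.
\end{defn}

The integral is $\Lambda$-linear in $\gamma$ and $\C[s]$-linear in $\eta$. A
product of two Euler integrals is an Euler integral for the product datum, with
variety $X\times X'$ and map $ff'$. The constant $1$ is the Euler integral of a
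point. So any polynomial over $\A$ in Euler integrals is a sum of Euler integrals.

\begin{nota}\label{nota:H}
For a perverse sheaf $P$ of $\C$-vector spaces on $T(\C)$, the complex
$R\Gamma_c(T,P\otimes\LL)$ is a perfect complex of $\Lambda$-modules. Its derived
fibre at $\chi$ is $R\Gamma_c(T,P\otimes\LL_\chi)$. We write $H(P)$ and
$H_\chi(P)$ for the cohomology of these two complexes in degree $0$.
\end{nota}

We use two vanishing theorems.
\begin{itemize}
\item[(V1)] $H^j_c(T,P\otimes\LL_\chi)=0$ for $j<0$ and all $\chi$ (Artin's
theorem, \cite[\S4.1]{BBD}).
\item[(V2)] $H^j_c(T,P\otimes\LL_\chi)=0$ for $j\ne0$ and all $\chi$ in a dense
Zariski open set (\cite{GL}; see \cite{LMW} for complex coefficients).
\end{itemize}
By (V1), $R\Gamma_c(T,P\otimes\LL)$ is locally on $\mathrm{Spec}\,\Lambda$ a
complex of free modules in degrees $\geqslant0$. Hence $H$ and $H_\chi$ are left
exact, $H(P)$ is torsion-free, and an element of $H(P)$ vanishes if its images in
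all the $H_\chi(P)$ vanish.

Let $\mathbf X_1,\dots,\mathbf X_N$ be Euler data, and put
\begin{equation}\label{eq:M}
M=\bigoplus_\nu{}^pH^0(Rf_{\nu!}\,\E_\nu[d_\nu]).
\end{equation}
Since $f_\nu$ is affine, $Rf_{\nu!}\,\E_\nu[d_\nu]$ has no perverse cohomology in
negative degrees. With (V1) this gives
$$
H(M)=\bigoplus_\nu H(\mathbf X_\nu),\qquad
H_\chi(M)=\bigoplus_\nu H^{d_\nu}_c(X_\nu,\E_\nu\otimes\LL_\chi).
$$
For $\gamma=(\gamma_\nu)$ and $\eta=(\eta_\nu)$ we write
$I(\gamma,\eta)=\sum_\nu I(\gamma_\nu,\eta_\nu)$.

\begin{prop}\label{prop:subsheaf}
If $I(\gamma,\eta)=0$, there is a perverse subsheaf $M'\subset M$ such that
$\gamma\in H(M')$ and $I(\gamma',\eta)=0$ for all $\gamma'\in H(M')$.
\end{prop}

\begin{proof}
Consider first one datum. The dual of $\E$ is the sheaf of horizontal sections of
the regular connection $\nabla=d+\sum u_j\,d\log g_j$ on
$\mathcal O_X\otimes A^\vee$. Let $\mathcal M$ be the zeroth cohomology of its
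direct image under $f$. This is a regular holonomic $\mathcal D_T$-module, which
we identify with its global sections. Factoring $f$ through its graph gives
(cf. \cite{LS})
$$
\mathcal M=\mathrm{coker}\Bigl(\nabla+\sum s_j\,d\log f_j:\
\Omega^{d-1}(X_\C)\otimes A^\vee[s]\to\Omega^d(X_\C)\otimes A^\vee[s]\Bigr).
$$
Here $t_j\partial/\partial t_j$ acts as $-s_j$, and $t_j$ sends $\eta(s)$ to
$f_j\,\eta(s+1_j)$, where $1_j$ is the $j$-th basis vector. For several data let
$\mathcal M$ be the direct sum.

For a regular holonomic $\mathcal D_T$-module $\mathcal N$, let
$\mathrm{Sol}(\mathcal N)$ be the Verdier dual of its de Rham complex. By the
Riemann--Hilbert correspondence \cite[Ch.~7]{HTT}, $\mathrm{Sol}$ is an exact
contravariant functor to perverse sheaves, and $\mathrm{Sol}(\mathcal M)=M$. Let
$a\in\C^r$ and $\chi=e^{2\pi i a}$. The top de Rham cohomology of
$\mathcal N\otimes t^a$ is $\mathcal N/(s-a)\mathcal N$. So the comparison theorem
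and Verdier duality give a perfect pairing
\begin{equation}\label{eq:pairing}
H_\chi(\mathrm{Sol}(\mathcal N))\times\mathcal N/(s-a)\mathcal N\to\C
\end{equation}
which is functorial in $\mathcal N$. As the correspondence is compatible with
direct images, for $\mathcal N=\mathcal M$ it is the integration pairing
$I(\cdot,\cdot)(a)$.

Let $\mathcal N\subset\mathcal M$ be the submodule generated by $\eta$, and let
$M'$ be the kernel of $M\to\mathrm{Sol}(\mathcal N)$. The elements of $\Lambda$
are periodic in $s$, so
$$
I(\gamma,t_j^{\pm1}\eta')(s)=I(\gamma,\eta')(s\pm1_j)\qquad(\eta'\in\mathcal M).
$$
Hence $I(\gamma,\eta')=0$ for all $\eta'\in\mathcal N$. By \eqref{eq:pairing}, the
image of $\gamma$ in $H_\chi(\mathrm{Sol}(\mathcal N))$ vanishes for every $\chi$.
So its image in $H(\mathrm{Sol}(\mathcal N))$ vanishes, and $\gamma\in H(M')$. If
$\gamma'\in H(M')$, the functoriality of \eqref{eq:pairing} gives
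$I(\gamma',\eta)(a)=0$ for all $a$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{$\ell$-adic conjugates of Euler integrals}\label{sec:l-adic}

We now define the conjugates and prove Theorem \ref{thm:Euler}. Then we give two
lemmas which connect it with the Galois action on paths.

Let $J$ be the augmentation ideal of $\Lambda=\C[\pi_1(T(\C))]$. The $J$-adic
completion of $\Lambda$ is $R$. Under $\bar\Q_\ell\simeq\C$, the local system
$\LL/J^m$ comes from a lisse sheaf on $T_k$, the truncated logarithm sheaf. Its
stalk at $t$ is spanned by the pro-$\ell$ paths from $1$ to $t$. Over $k_\infty$ it
is a sheaf of modules over the constant ring $\Lambda/J^m$. In the same way $\E$
comes from a lisse sheaf on $X$. Since $R\Gamma_c(X,\E\otimes\LL)$ is perfect,
$$
H(\mathbf X)\otimes_\Lambda R=\varprojlim_m H^d_c(X_{\bar k},\E\otimes\LL/J^m).
$$
Therefore $G_\infty$ acts $R$-linearly on this module.

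\begin{defn}\label{def:conjugate}
Extend $I(\cdot,\eta)$ to $H(\mathbf X)\otimes_\Lambda R$ by linearity. For
$I=I(\gamma,\eta)$ and $\sigma\in G_\infty$, put
$I^\sigma=I(\sigma\gamma,\eta)\in R$.
\end{defn}

A priori $I^\sigma$ depends on the presentation $(\mathbf X,\gamma,\eta)$ of $I$.
The logarithm sheaf is multiplicative and cross products are Galois equivariant.
So $(II')^\sigma=I^\sigma I'^\sigma$ for the product presentation.

If $\chi$ has $\ell$-power order, $\LL_\chi$ is a Kummer sheaf defined over a finite
extension $k'\subset k_\infty$ of $k$, and $G_{k'}$ acts on $H_\chi(M)$. Such
characters are Zariski dense in $\mathrm{Spec}\,\Lambda$.

\begin{prop}\label{prop:key}
Let $M$ be as in \eqref{eq:M}. Let $\chi$ be a character of $\ell$-power order at
which the vanishing {\rm(V2)} holds for all simple constituents of $M$. If
$\sigma\in G_\infty$ acts trivially on $H_\chi(M)$, then $I(\gamma,\eta)=0$ implies
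$I(\sigma\gamma,\eta)=0$.
\end{prop}

\begin{proof}
The sheaf $M$ comes from an $\ell$-adic perverse sheaf on $T_k$. The functor from
$\bar\Q_\ell$-perverse sheaves on $T_{\bar k}$ to perverse sheaves on $T(\C)$ is
exact and fully faithful (\cite[\S6.1]{BBD}). It preserves simple objects, because
topological fundamental groups are dense in \'etale ones. By induction on the
length, its image is closed under subobjects. So $G_k$ permutes the perverse
subsheaves of $M$.

Let $M'$ be as in Proposition \ref{prop:subsheaf}, and let $M''$ be its image under
$\sigma$. By transport of structure,
$$
\sigma\bigl(H(M')\otimes R\bigr)=H(M'')\otimes R,\qquad
\sigma H_\chi(M')=H_\chi(M'').
$$
The hypothesis on $\sigma$ gives $H_\chi(M')=H_\chi(M'')$ inside $H_\chi(M)$. By
left exactness, $H_\chi(M'\cap M'')=H_\chi(M'')$.

For every subquotient $P$ of $M$, both $\dim H_\chi(P)$ and the rank of $H(P)$ are
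equal to the Euler characteristic of $P$, by the choice of $\chi$. Hence
$H(M'')/H(M'\cap M'')$ is a torsion module. The functional $I(\cdot,\eta)$ kills
$H(M'\cap M'')$ and takes values in the domain $R$. So it kills
$H(M'')\otimes R$, which contains $\sigma\gamma$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:Euler}.}
The ring $\A$ is noetherian, so the ideal of relations among $I_1,\dots,I_N$ has
finitely many generators. Each generator says that a sum of Euler integrals for
product data vanishes. Form $M$ from all the data which occur, choose $\chi$ as in
Proposition \ref{prop:key}, and let $\rho$ be the representation on $H_\chi(M)$.
\qed

\medskip
Fix paths $p_1,\dots,p_N$ as in the introduction. Let $V$ be the direct sum of the
unipotent completions of the $\Q_\ell$-spans of the corresponding path torsors. It
is filtered by the powers of the augmentation ideal, and $G_k$ acts on
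$\mathrm{gr}^jV$ by the $j$-th power of the cyclotomic character. Let $U$ be the
Zariski closure of the image of $G_\infty$; it is pro-unipotent. Let $U^{>w}$ be
the subgroup of those $u$ for which $u-1$ raises the filtration by more than $w$,
so that $U^{>0}=U$. For $u\in U(\C)$ the series $G(up_\nu)$ is defined, and its
coefficients are regular functions of $u$.

\begin{lem}\label{lem:closure}
Let $k'\subset k_\infty$ be finite over $k$, and let $\rho=\bigoplus\rho_\nu$ be a
continuous finite-dimensional $\ell$-adic representation of $G_{k'}$. Let
$\tau\in G_{k'}$ have cyclotomic character $\lambda$ of infinite order. Suppose that
for $j>w$ the number $\lambda^j$ is never a quotient of two eigenvalues of the same
$\rho_\nu(\tau)$. Then the Zariski closure in $U$ of any open subgroup of
$G_\infty\cap\ker\rho$ contains $U^{>w}$.
\end{lem}

\begin{proof}
We may replace $V$ by a finite-dimensional truncation. Let $\mathfrak g$ be the
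$\Q_\ell$-Lie algebra of the image of $G_{k'}$ in
$\GL(V)\times\Z_\ell^\times\times\prod\GL(\rho_\nu)$. Let $\mathfrak g^{>w}$ be the
sum of the generalized eigenspaces of $\mathrm{Ad}(\tau)$ for the eigenvalues
$\lambda^j$ with $j>w$. It projects to zero in all factors but the first. So it lies
in the Lie algebra of the image of $G_\infty\cap\ker\rho$, and of any open subgroup
of this group.

A Lie algebra of nilpotent matrices is algebraic. Hence $\mathrm{Lie}\,U$ is the Lie
algebra of the image of $G_\infty$, and lies in the image of $\mathfrak g$. The
eigenvalues of $\mathrm{Ad}(\tau)$ on $\mathrm{Lie}\,U^{>w}$ are among the
$\lambda^j$ with $j>w$. So $\mathrm{Lie}\,U^{>w}$ lies in the image of
$\mathfrak g^{>w}$.
\end{proof}

\begin{nota}\label{nota:family}
(1). A {\it system} is a collection $E=(E_c)_{c\in\Sigma}$ of square matrices over
$\C[s]$, indexed by a finite set $\Sigma\subset k$, which are simultaneously strictly
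triangularizable at $s=0$ and whose eigenvalues are linear forms. Its {\it solutions}
are the solutions of $y'=\sum_c\frac{E_c}{z-c}\,y$ with coefficients in $R$. The value
of a solution at a tangential base point means its regularized value. The series
$G(p)$, in letters $e_c$, is defined for paths on $\mathbb A^1\setminus\Sigma$ as
before. It extends to \'etale paths through their images in the unipotent completion.

(2). A {\it family} over a dense open $S\subset\mathbb A^1_k$ is an Euler datum with a
smooth morphism $\pi$ from its variety to $S$, of relative dimension $d$, which is a
locally trivial fibration on complex points. The groups $H$ of the fibres form a local
system $\K$ of $\Lambda$-modules. Its completion $\K\otimes R$ is the limit of the
lisse sheaves $\K_m=R^d\pi_!(\E\otimes\LL/J^m)$. So \'etale paths $p$ between
$k$-rational or tangential base points act on its stalks, and
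\begin{equation}\label{eq:equivariance}
\sigma\circ p_*=(\sigma p)_*\circ\sigma\qquad(\sigma\in G_\infty).
\end{equation}
A relative form $\eta$ and a local section $\gamma$ of $\K\otimes R$ give a function
$z\mapsto I(\gamma_z,\eta)\in R$ with holomorphic coefficients.
\end{nota}

\begin{lem}\label{lem:transport}
Let $E$ be a system with no pole in $S$, and let $\K$ be the direct sum of the local
systems of finitely many families over $S$. Let $\Per(\gamma)$ be a column vector whose
components are sums of functions $I(\gamma_z,\eta)$ with fixed forms $\eta$. Let $p$
be an \'etale path from $x$ to $x'$, and let $\gamma\in\K_x\otimes R$. If
$\Per(\gamma)$ is a solution of $E$, then so is $\Per(p_*\gamma)$, and
$$
\Per(p_*\gamma)(x')=G(p)(E)\cdot\Per(\gamma)(x).
$$
\end{lem}

\begin{proof}
We work modulo $J^m$. The sections of $\K_m$ which $\Per$ sends to solutions form a
local subsystem $\K'$, and so does the kernel $\K''$ of $\Per$. Both are lisse
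subsheaves over $\bar k$, since the topological fundamental group is dense. The
quotient $\K'/\K''$ embeds in the local system of solutions modulo $J^m$, which is
unipotent. So \'etale paths act on it through the unipotent completion, and the
formula follows from the case of topological paths.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transfer of hypergeometric identities}\label{sec:transfer}

In this section we show that Euler's integral formula is compatible with the
Galois action, and deduce Theorems \ref{thm:Galois} and \ref{thm:motivic}.

\begin{nota}\label{nota:Y}
Let $a_\nu,b_\nu$ satisfy \eqref{eq:nonres}, and put $d=n-1$. Let
$$
\Y=\{(t,z)\in\X^d\times\mathbb A^1\mid zt_1\cdots t_d\ne1\},
$$
with projection $\pi:\Y\to\mathbb A^1$ and fibres $Y_z$. The function
$$
\psi=(1-zt_1\cdots t_d)^{-a_n}\prod_{\nu=1}^d t_\nu^{a_\nu}(1-t_\nu)^{b_\nu-a_\nu}
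$$
is of the form $f^s$. So $\Y$ and the $Y_z$ with $z\in k$ are Euler data, with $e=0$.
We put
$$
\K=R^d\pi_!\LL,\qquad
\omega_j=\psi^{-1}\theta^j(\psi)\,\frac{dt_1}{t_1}\cdots\frac{dt_d}{t_d},\qquad
\Per(\gamma)=\bigl(I(\gamma_z,\omega_j)\bigr)_{0\leqslant j<n}.
$$
\end{nota}

In the coordinates $t_1,\,t_1t_2,\,\dots,\,t_1\cdots t_d$, the fibre $Y_z$ is the
complement of a hyperplane arrangement whose intersection lattice is constant for
$z\ne0,1$. So $\pi$ is a family over $\X$ (\cite{R}). For $c=0,1$ the stalk of $\K$
at $c$ is $H(Y_c)$. A cycle in $Y_c$ is also a cycle in the nearby fibres, which gives
the cospecialization maps
$$
H(Y_0)\to\K_{\vec{01}},\qquad H(Y_1)\to\K_{\vec{10}}.
$$
After tensoring with $R$ they are Galois equivariant, since they come from the
constructible sheaves $R^d\pi_!(\LL/J^m)$ on $\mathbb A^1_k$. By Lemma \ref{lem:pure},
$H(Y_z)$ has rank $1$ for $z=0$, rank $n$ for $z\ne0,1$, and rank $n-1$ for $z=1$ if
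$q\ne0$.

\begin{prop}\label{prop:Euler formula}
{\rm(1).} Over $\X$, the map $\Per$ identifies $\K\otimes K$ with the $K$-span of the
solutions of $(E_0,E_1)$.

{\rm(2).} Let $F_j$ be non-resonant. There are Euler integrals $D$ on $Y_0$ and $I$ on
$Y_z$ (on $Y_1$ if $z=\vec{10}$) such that
$$
D^\sigma\ne0\quad\text{and}\quad D^\sigma F_j^\sigma=I^\sigma
\qquad\text{for all }\sigma\in G_\infty .
$$
\end{prop}

\begin{proof}
(1). Let $\gamma_0\in H(Y_0)$ be the product of $d$ Pochhammer contours. Then
$$
\beta:=I(\gamma_0,\omega_0)=\prod_{\nu=1}^d
(1-e^{2\pi i a_\nu})(1-e^{2\pi i(b_\nu-a_\nu)})\,B(a_\nu,1+b_\nu-a_\nu)\ne0 .
$$
Expanding $\psi$ in powers of $z$, we see that $\Per(\gamma_0)$ is $\beta$ times the
hypergeometric solution. Its value at $\vec{01}$ is $\beta v$, where
$v=(1,0,\dots,0)^t$.

The local monodromy at $1$ is conjugate to $e^{2\pi i E_1}$. Only the last row of $E_1$
is nonzero, and its trace is $-q$. So this monodromy is a pseudo-reflection of
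determinant $e^{-2\pi i q}$. Suppose the monodromy representation over $K$ had a
proper nonzero invariant subspace. The pseudo-reflection would act trivially on this
subspace or on the quotient. Then $e^{2\pi i E_0}$ and $e^{2\pi i(E_0+E_1)}$ would
have a common eigenvalue, contrary to \eqref{eq:nonres}. So the continuations of
$\Per(\gamma_0)$ span all solutions. As $\K$ has rank $n$, the claim follows.

(2). Since $H(Y_0)$ has rank one, $\sigma\gamma_0$ is a nonzero $K$-multiple of
$\gamma_0$. Hence $\beta^\sigma\ne0$, and $\Per(\sigma\gamma_0)$ is the solution with
value $\beta^\sigma v$ at $\vec{01}$. By \eqref{eq:equivariance} and Lemma
\ref{lem:transport},
\begin{equation}\label{eq:value}
\Per(\sigma p_*\gamma_0)(z)=\beta^\sigma\,G(\sigma p)(E_0,E_1)\,v .
\end{equation}
For $z\in\X(k)$ this proves the claim, with $D=\beta$ and
$I=I(p_*\gamma_0,\omega_j)$.

Let $z=\vec{10}$, and let $x$ be the small positive loop around $1$ based there. The
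kernel of $H(Y_1)\to\K_{\vec{10}}$ consists of sections of $\K$ supported at $1$. The
fibres of $\pi$ are smooth and affine, so $R^j\pi_!\LL=0$ for $j<d$, and
$$
H^0_c(\mathbb A^1,\K)=H^d_c(\Y,\LL).
$$
This group vanishes because $\Y$ is smooth and affine of dimension $d+1$. Thus
$H(Y_1)$ injects into $\K_{\vec{10}}$. Its image is fixed by $x$ and has rank $n-1$,
so it spans the fixed space of $x$ over $\mathrm{Frac}\,\Lambda$. Hence there are
$\gamma_1\in H(Y_1)$ and $0\ne\kappa\in\Lambda$ with
$$
\gamma_1=\kappa\bigl((xp)_*\gamma_0-e^{-2\pi i q}\,p_*\gamma_0\bigr)
\quad\text{in }\K_{\vec{10}} .
$$
For $\sigma\in G_\infty$ we have $\sigma(xp)=x\,\sigma(p)$ as pro-$\ell$ paths. So
\eqref{eq:value} gives
$$
\Per(\sigma\gamma_1)(\vec{10})=
\kappa\beta^\sigma\,(e^{2\pi i E_1}-e^{-2\pi i q})\,G(\sigma p)(E_0,E_1)\,v .
$$
The solution $\Per(\sigma\gamma_1)$ is holomorphic at $1$, so the $j$-th component of
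the left-hand side is $I(\sigma\gamma_1,\omega_j)$. For $j\leqslant n-2$, the $j$-th row
of $e^{2\pi i E_1}$ is that of the identity. We may therefore take
$D=\kappa(1-e^{-2\pi i q})\beta$ and $I=I(\gamma_1,\omega_j)$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:Galois}.}
Write each series as $I/D$ by Proposition \ref{prop:Euler formula} and clear
denominators. The identity then says that a sum of Euler integrals vanishes, each taken
on a product of varieties $Y_z$ and $Y_0$. Choose $\chi$ as in Proposition
\ref{prop:key}, and so that Lemma \ref{lem:pure} applies to every factor. Let
$\rho=\bigoplus\rho_\nu$ be the representation on $H_\chi(M)$, with one summand for
each product. By Propositions \ref{prop:key} and \ref{prop:Euler formula}, the
conjugate identity holds for $\sigma\in G_\infty\cap\ker\rho$.

By Lemma \ref{lem:pure} and the K\"unneth formula, each $\rho_\nu$ is pure. Let $\tau$
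be a Frobenius element at a sufficiently large prime $\mathfrak p$. Its cyclotomic
character is $N\mathfrak p$, while a quotient of two eigenvalues of $\rho_\nu(\tau)$
has absolute value $1$. By Lemma \ref{lem:closure} with $w=0$, the group
$G_\infty\cap\ker\rho$ is Zariski dense in $U$. Each Taylor coefficient of the
identity is a regular function on $U$. So the identity holds with every path $p$
replaced by $up$, for all $u\in U(\C)$, and in particular for all
$\sigma\in G_\infty$.
\qed

\medskip
We recall the facts on motivic periods that we need (\cite{DG}). Let
$G^{\mathrm{mot}}$ be the Betti Tannaka group of mixed Tate motives over $\mathcal O$,
and $U^{\mathrm{mot}}$ its unipotent radical.
\begin{itemize}
\item[(M1)] $\mathrm{Spec}\,\PP$ is a torsor under $G^{\mathrm{mot}}$. The homomorphisms
$\xi:\PP\to\C$ which agree with $\per$ on $\PP_w$ are the translates of $\per$ by the
elements $u\in W_{-2w-2}U^{\mathrm{mot}}(\C)$, and then $\xi(G^\mm(p))=G(up)$. The ring
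$\PP$ is a polynomial ring over $\PP_w$, and $\PP_0=\Q[\Lef^{\pm1}]$.
\item[(M2)] The image of $G_\infty$ in $U^{\mathrm{mot}}(\Q_\ell)$ is Zariski dense.
Indeed, it is dense in the abelianization by Soul\'e's theorem that the $\ell$-adic
regulators on $K_{2j-1}(\mathcal O)\otimes\Q_\ell$ are injective (cf. \cite{HM}). So
$W_{-2w-2}U^{\mathrm{mot}}$ acts on $V$ through $U^{>w}$.
\item[(M3)] For $\mathcal O=\Z$, the motivic Lie algebra injects into
$\mathfrak{grt}_1$ (\cite{Br}) and is equal to it (\cite{OAI,W}). Hence every
associator over a field of characteristic zero is $(\xi(\Lef),\xi(\Phi^\mm))$ for a
homomorphism $\xi$ from $\PP$ to that field.
\end{itemize}

\noindent{\bf Proof of Theorem \ref{thm:motivic}.}
Let $Q^\mm$ be an element of the subalgebra with period zero. Replacing $\Lef$ by
$2\pi i$ in an expression for $Q^\mm$ gives an identity as in Theorem
\ref{thm:Galois}. We have seen that it holds along $U(\C)$. By (M1) and (M2), each
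Taylor coefficient of $Q^\mm$ is killed by every $\bar\Q$-linear homomorphism
$\xi:\PP\otimes\bar\Q\to\C$ with $\xi(\Lef)=2\pi i$. Now $\PP\otimes\bar\Q$ is a
polynomial ring over $\bar\Q[\Lef^{\pm1}]$, and $2\pi i$ is transcendental. So
$Q^\mm=0$. The last assertion follows from (M3).
\qed

\begin{rem}
Theorem \ref{thm:motivic} gives identities with coefficients in $\Q_\ell$, valid on all
of $G_k$. Take any $\xi:\PP\to\Q_\ell$, with associator $(\mu,\varphi)$, and let
$\iota_\varphi$ be the corresponding comparison map of \cite{F}. The translate of $\xi$
by $\sigma\in G_k$ sends $G^\mm(p)$ to $\xi(G^\mm(p))\,\iota_\varphi(f^z_\sigma)$. So
every identity over $\Q[s]$ among non-resonant series holds for these products. For
$p=\dch$ and Gauss's formula, this is the identity behind the $\ell$-adic Gauss theorem
of \cite{F}.
\end{rem}

\begin{exa}
Kummer's theorem (\cite{AAR}) can be written as
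$$
{}_2F_1(2a,b;1+2a-b;-1)={}_2F_1(a,-b;1+2a-b;1).
$$
Both sides are non-resonant. So it holds for the motivic series and for all the Galois
conjugates.

Gamma factors can be handled as follows. Let $\Gamma_\varphi(t)$ be the gamma function
of an associator $\varphi$, which corresponds to $\Gamma(1+t)$ up to an exponential
factor. By \cite{F}, the $\varphi$-version of $b(u,v)={}_2F_1(-u,-v;1;1)$ is
$\Gamma_\varphi(u+v)/\Gamma_\varphi(u)\Gamma_\varphi(v)$. This series is non-resonant
when $u,v,u+v\ne0$, and $b(u,-u)=b(u,u)b(2u,-u)$. So every product
$\prod\Gamma(1+l_\nu)^{m_\nu}$ with linear forms $l_\nu$ and $\sum m_\nu l_\nu=0$ is a
Laurent monomial in non-resonant series.

For instance, take $n=4$, upper parameters $(a,b,c,d)$ and
$(b_1,b_2,b_3)=(a-b,a-c,a-d)$, and put $F_j^\varphi=[\varphi(E_0,E_1)]_{j0}$. Dougall's
${}_5F_4$ sum (\cite{AAR}) yields, for every associator $\varphi$,
$$
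aF^\varphi_0+2F^\varphi_1=a\,
\frac{\Gamma_\varphi(a-b)\Gamma_\varphi(a-c)\Gamma_\varphi(a-d)\Gamma_\varphi(a-b-c-d)}
{\Gamma_\varphi(a)\Gamma_\varphi(a-b-c)\Gamma_\varphi(a-b-d)\Gamma_\varphi(a-c-d)} .
$$
\end{exa}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Resonant systems and multiple zeta values}\label{sec:resonant}

In this section we prove Theorem \ref{thm:finite}. We first express the solutions of a
system by Euler integrals. Then we recover the regularized transport from monodromy at
an ordinary point.

All discs in $\C$ are assumed to have a rational centre. An {\it Euler function} on a
disc $\Delta$ is a sum of functions $z\mapsto I(\gamma_z,\eta)$, where $\gamma$ is a
section over $\Delta$ of the local system $\K$ of a family whose base contains $\Delta$.
Taking fibre products, we see that Euler functions form an $\A$-algebra. It contains
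the Euler integrals as constants. It also contains $(z-c)^{\pm1}$, $\log(z-c)$ and
$(z-c)^l$, for $c\in k\setminus\Delta$ and linear forms $l$.

\begin{lem}\label{lem:calculus}
{\rm(1).} For a relative form $\eta$ of a family, there is a relative form $\eta'$ with
$\frac{d}{dz}I(\gamma_z,\eta)=I(\gamma_z,\eta')$ for all local sections $\gamma$ of
$\K\otimes R$.

{\rm(2).} An Euler function has a primitive which is an Euler function on a smaller
disc.
\end{lem}

\begin{proof}
(1). The total space is affine and smooth over the base. So $d/dz$ lifts to an algebraic
vector field, and we take the Lie derivative of the integrand.

(2). Let $h(z)=I(\gamma_z,\eta)$ come from $\pi:\Y\to S$, and let $c$ be the centre of
$\Delta$. Consider
$$
\{(y,z)\in\Y\times S\mid\pi(y)\ne z,\ \pi(y)\ne c\},
$$
with the additional units $\pi(y)-z$ and $\pi(y)-c$, whose exponents $u,u'$ satisfy
$u^2=u'^2=0$. Its projection to $z$ is a family over a dense open subset of $S$. Carry
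$\gamma$ along a Pochhammer contour in $\Delta$ around $c$ and $z$. The integral of
$d\pi\wedge\eta$ over the resulting cycle is
$$
(1-e^{2\pi i u})(1-e^{2\pi i u'})\int_c^z(x-z)^u(x-c)^{u'}h(x)\,dx .
$$
Its coefficient of $uu'$ is $(2\pi i)^2\int_c^zh(x)\,dx$.
\end{proof}

We say that a system is {\it of Euler type} if, on some disc, it has a matrix solution
with nonzero determinant whose entries are Euler functions. By analytic continuation it
then has one on every disc which avoids a certain finite set.

\begin{lem}\label{lem:type}
The following systems are of Euler type.

{\rm(1).} Systems of size one, and systems with only one nonzero matrix $E_c$.

{\rm(2).} The pairs $(E_0,E_1)$ of the introduction, for arbitrary linear forms
$a_\nu,b_\nu$.

{\rm(3).} Block triangular systems whose diagonal blocks are of Euler type.
\end{lem}

\begin{proof}
(1). Take $\prod_c(z-c)^{E_c}$. In the second case, its entries are
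$\C(s)$-combinations of functions $(z-c)^l\log^j(z-c)$, and we clear denominators.

(2). Add new independent variables $u$ to the $2n-1$ parameters. Then
\eqref{eq:nonres} holds for the variables $(s,u)$. Proposition
\ref{prop:Euler formula}\,(1) gives a matrix solution $P(z)$ with nonzero determinant,
whose Taylor coefficients in $u$ are Euler functions. Let $z_1$ be the centre of the disc
and $\delta=\det P(z_1)$. Then
$$
P(z)\,\mathrm{adj}P(z_1)=\delta\cdot P(z)P(z_1)^{-1}.
$$
The last factor is the transport from $z_1$ to $z$, whose entries lie in $\C[[s,u]]$.
Choose a monomial in $u$ of least degree occurring in $\delta$. Its coefficient on the
left-hand side is a matrix of Euler functions. On the right-hand side it is a nonzero
multiple of the transport for $u=0$.

(3). We may assume that the coefficient matrix of the equation is
$\left(\begin{smallmatrix}A_1&0\\ B&A_2\end{smallmatrix}\right)$, and that $P_1,P_2$ are
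suitable solutions for $A_1,A_2$. By Liouville's formula,
$\det P_2=\delta\prod_c(z-c)^{l_c}$ with linear forms $l_c$ and $0\ne\delta\in R$. So
$\delta$ and the entries of $\delta P_2^{-1}$ are Euler functions. By Lemma
\ref{lem:calculus} we may take
$$
\begin{pmatrix}\delta P_1&0\\ P_2\int\delta P_2^{-1}BP_1\,dz&P_2\end{pmatrix}.
$$
\end{proof}

Let $E$ be a system and $c\in\Sigma$. We define a system $\tilde E=\tilde E^{(c)}$,
acting on pairs $(Z,Z')$ of square matrices, by
$$
\tilde E_c(Z,Z')=(E_cZ,\ Z+Z'E_c),\qquad
\tilde E_{c'}(Z,Z')=(E_{c'}Z,\ 0)\quad(c'\ne c).
$$
By Lemma \ref{lem:type}, it is of Euler type if $E$ is.

\begin{lem}\label{lem:loop}
Let $G$ be a group-like series in the letters $e_{c'}$ $(c'\in\Sigma)$, and let $t$ be its
coefficient of $e_c$. Let $\mathcal B$ be the lower left block of
$(Ge^{2\pi i e_c}G^{-1})(\tilde E)$, a linear operator on matrices. Then $\mathcal B$ is
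invertible over $R$, and
$$
\mathcal B\bigl(G(E)\bigr)=2\pi i\,e^{(t+2\pi i)E_c}.
$$
\end{lem}

\begin{proof}
Put $L=Ge^{2\pi i e_c}G^{-1}$. It equals $1+2\pi i e_c$ up to terms of degree at least
$2$. So $\mathcal B-2\pi i$ is a series without constant term in the left
multiplications by the $E_{c'}$ and the right multiplication by $E_c$. It is nilpotent at
$s=0$, and $\mathcal B$ is invertible.

Let $\mathcal C$ be the lower left block of $G(\tilde E)$, and put $Q=e^{2\pi i E_c}$. The
lower right blocks of $G(\tilde E)$ and $L(\tilde E)$ are the right multiplications by
$e^{tE_c}$ and $Q$. Also $e^{2\pi i\tilde E_c}(1,0)=(Q,2\pi iQ)$. Apply
$LG=Ge^{2\pi i e_c}$ to the vector $(1,0)$ and compare the second components:
$$
\mathcal B(G(E))+\mathcal C(1)Q=\mathcal C(Q)+2\pi i\,Qe^{tE_c}.
$$
All the operators commute with right multiplication by $E_c$. So
$\mathcal C(Q)=\mathcal C(1)Q$.
\end{proof}

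\noindent{\bf Proof of Theorem \ref{thm:finite}.}
Let $\Sigma$ consist of $0$, $1$ and the end points of the paths, and put $E_c=0$ for
$c\ne0,1$. Let $\hat E$ be the direct sum of the systems $\tilde E^{(c)}$ for
$c\in\Sigma$. By Lemma \ref{lem:type}, it has a matrix solution $P$ of Euler functions,
with nonzero determinant, on a disc with centre $z_0$. Let $S$ be the intersection of
the bases of the families involved, with $\Sigma$ removed. We may assume $z_0\in S$.

On $\X$, each $p_\nu$ is homotopic to $p'^{-1}p''$, where $p'$ and $p''$ are paths in
$S$ from $k$-rational tangential base points at points of $\Sigma$ to $z_0$. Let $p$ be
one of these finitely many paths, starting at $c$. Let $\delta$ be the loop at $z_0$
which goes back along $p$, turns once around $c$, and returns along $p$. Let $P_\delta$
be the continuation of $P$ along $\delta$. The entries of $P(z_0)$ and $P_\delta(z_0)$
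are sums of Euler integrals, and
\begin{equation}\label{eq:monodromy}
G(\delta)(\hat E)=P_\delta(z_0)P(z_0)^{-1},\qquad
G(\delta)=G(p)e^{2\pi i e_c}G(p)^{-1}.
\end{equation}
The coefficient $t$ of $e_c$ in $G(p)$ is a logarithm of an element $y\in k^\times$. The
entries of $e^{(t+2\pi i)E_c}$ are combinations, over $\mathrm{Frac}\,\A$, of the
zero-dimensional Euler integrals $t^je^{tl}$, with $l$ a linear form. Thus Lemma
\ref{lem:loop} expresses the entries of $G(p)(E)$, and hence those of the
$G(p_\nu)(E_0,E_1)$, as rational functions of finitely many Euler integrals.

We next check that these expressions survive conjugation. Write a column of $P$ as
$\Per(\gamma)$, as in Lemma \ref{lem:transport}. For $\gamma'\in\K_{z_0}\otimes R$, the
vector $\Per(\gamma')$ is a solution if and only if all derivatives at $z_0$ of
$$
\Bigl(\frac{d}{dz}-\sum_c\frac{\hat E_c}{z-c}\Bigr)\Per(\gamma')
$$
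vanish. These are $R$-linear conditions on a finitely generated module, so finitely many
of them imply the rest. By Lemma \ref{lem:calculus}\,(1), for $\gamma'=\gamma$ they are
linear relations among Euler integrals. Add these integrals to our finite list, and let
$\rho$ be given by Theorem \ref{thm:Euler}. Enlarge $\rho$ by the Kummer representations
of the elements $y$.

Let $\sigma\in G_\infty\cap\ker\rho$. Then $\Per(\sigma\gamma)$ is a solution. So
\eqref{eq:equivariance} and Lemma \ref{lem:transport} give
$$
P_\delta(z_0)^\sigma=G(\sigma\delta)(\hat E)\,P(z_0)^\sigma .
$$
Each Taylor coefficient of $\det P(z_0)^\sigma$ is an $\ell$-adically continuous function
of $\sigma$. So this determinant is nonzero on an open subgroup $G'$ of
$G_\infty\cap\ker\rho$. Further, $G(\sigma\delta)=G(\sigma p)e^{2\pi i e_c}G(\sigma
p)^{-1}$. As $\sigma$ fixes the $\ell$-power roots of $y$, it changes neither $t$ nor the
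integrals $t^je^{tl}$. Hence, for $\sigma\in G'$, both \eqref{eq:monodromy} and Lemma
\ref{lem:loop} apply to the conjugates. The entries of the $G(\sigma p_\nu)(E_0,E_1)$ are
therefore given by the same rational functions of the conjugate integrals, with nonzero
denominators. By Theorem \ref{thm:Euler}, they satisfy every relation over $\A$ satisfied
by the entries of the $G(p_\nu)(E_0,E_1)$.

Choose any $\tau$ in the domain of $\rho$ whose cyclotomic character has infinite order.
Since $\rho$ is finite-dimensional, the hypothesis of Lemma \ref{lem:closure} holds for
some $w$. So all the relations hold for the $G(up_\nu)(E_0,E_1)$ with $u\in U^{>w}(\C)$.

Now (1) follows from (M1) and (M2). For (2), write a Taylor coefficient as a polynomial
over $\PP_w$. By (1), applying $\per$ to its coefficients gives a complex polynomial
which vanishes everywhere. So these coefficients lie in $\ker(\per|_{\PP_w})$.

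For (3) take $k=\Q$. By (M1)--(M3), $\varphi=G(u\,\dch)$ for some $u\in U(\C)$. This
element fixes the small loops at $\vec{01}$ and $\vec{10}$. By assumption it fixes
$\dch$ modulo the $(w+1)$-st power of the augmentation ideal. These three paths generate
the groupoid, so $u\in U^{>w}(\C)$.
\qed

\begin{rem}
(1). Some condition on the parameters is needed in Theorem \ref{thm:Galois}. For pairs of
hypergeometric type, $\zeta(3)$ is a constant entry of some $\Phi_\KZ(E_0,E_1)$. The
relation $y-\zeta(3)=0$ has coefficients in $\A$, and it fails for every $\sigma$ on which
the third Soul\'e character is nonzero.

(2). Theorems \ref{thm:Galois}--\ref{thm:finite} concern expansions at integral
parameters. Formulas with fractional shifts, such as Watson's and Clausen's, are
relations among Euler integrals on cyclic covers. They fall under Theorem
\ref{thm:Euler} only.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
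\appendix
\section{On the cohomology of $Y_z$}

The following lemma was used in \S\ref{sec:transfer}. It belongs to Katz's theory of
hypergeometric sheaves \cite[Ch.~8]{K1}, and we include a direct proof.

\begin{lem}\label{lem:pure}
Let $Y_z$ be as in Notation \ref{nota:Y}, with $z\in k$, and assume $q\ne0$ if $z=1$. For
$\chi$ in a dense Zariski open set, $H^j_c(Y_z,\LL_\chi)=0$ for $j\ne d$, and
$H^d_c(Y_z,\LL_\chi)$ has dimension $1$, $n-1$ or $n$ according as $z=0$, $z=1$ or
$z\ne0,1$. If such a $\chi$ has finite order, this Galois representation is pure.
\end{lem}

\begin{proof}
We require that the elements $e^{2\pi i(a_\nu-b_{\nu'})}$, and $e^{2\pi i q}$ if $z=1$, do
not take the value $1$ at $\chi$.

On $Y_0=\X^d$ the local system is a product of nontrivial rank one local systems on $\X$.
Each has one-dimensional $H^1_c$ and no other cohomology with compact support. This
settles the case $z=0$.

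Let $z\ne0$ and put $t_n=(zt_1\cdots t_d)^{-1}$. Then
$$
Y_z=\{t\in\X^n\mid t_1\cdots t_n=z^{-1}\},
$$
and $\psi$ is a constant multiple of
$\prod_{\nu=1}^nt_\nu^{a_\nu}(1-t_\nu)^{b_\nu-a_\nu}$. Let $y$ be a boundary point of
$Y_z$ in $(\mathbb P^1)^n$. We claim that $y$ has a basis of neighbourhoods whose
intersections with $Y_z$ carry a free circle action with nontrivial monodromy along the
orbits. There are three cases.
\begin{itemize}
\item If $y\notin\mathbb G_m^n$, there are indices with $t_\nu(y)=0$ and
$t_{\nu'}(y)=\infty$. Rotate $t_\nu$ and $t_{\nu'}$ in opposite directions. The monodromy
is $e^{2\pi i(a_\nu-b_{\nu'})}$.
\item If $y\in\mathbb G_m^n$ and some but not all of its coordinates are $1$, the
corresponding functions $t_\nu-1$ are part of a coordinate system. Rotate one of them. The
monodromy is $e^{2\pi i(b_\nu-a_\nu)}$.
\item If $y=(1,\dots,1)$, then $z=1$. Rotate all the $\log t_\nu$ simultaneously. The
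monodromy is $e^{-2\pi i q}$.
\end{itemize}
So these intersections have no cohomology with coefficients in $\LL_\chi$, and
$H^j_c(Y_z,\LL_\chi)\to H^j(Y_z,\LL_\chi)$ is an isomorphism for all $j$. Since $Y_z$ is
smooth and affine, both groups vanish for $j\ne d$. If $\chi$ has finite order, the source
has weights $\leqslant d$ and the target has weights $\geqslant d$ (\cite{De}). So they are
pure.

Finally, $Y_z$ is the complement in $\X^d$ of the variety $Y_z$ of dimension $d-1$. Its
Euler characteristic $\epsilon_d$ thus satisfies $\epsilon_d=(-1)^d-\epsilon_{d-1}$. We
have $\epsilon_0=1$ for $z\ne1$ and $\epsilon_0=0$ for $z=1$, which gives the dimensions.
\end{proof}

\end{document}
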